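\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{introthm}{Theorem}
\newtheorem{introprop}[introthm]{Proposition}
\newtheorem*{problem}{Problem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\SO}{\mathrm{SO}_0}
\newcommand{\Spin}{\mathrm{Spin}_0}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Non-discrete maximal representations]{Non-discrete maximal representations of higher dimensional hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
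\keywords{Maximal representation, Euler number, $L^2$-signature, right-angled polytope, measurable cocycle}

\begin{abstract}
Let $\Gamma$ be a torsion-free lattice in $\SO(n,1)$, with $n$ even. The Euler class of $\SO(n,q)$ gives the Toledo invariant when $n=2$ and the volume invariant when $q=1$. In both cases, representations with maximal invariant are discrete and faithful. We show that the common generalization of these two theorems is false.

We define the Euler number of a representation $\Gamma\to\SO(n,q)$ as a twisted $L^2$-signature, and we bound it sharply by $|\chi(\Gamma)|$. For $n=4,6,8$ we find non-uniform lattices whose holonomy deforms through maximal representations, none of which is discrete and faithful. For $n=4$ one can take $q=2$, and all but countably many representations in the deformation are injective with dense image.

Finally, every uniform lattice in $\SO(4,1)$ has a measurable cocycle which attains the same bound and takes values in a product of two surface groups.
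\end{abstract}

\maketitle

\section{Introduction}

A representation of a surface group into a Lie group of Hermitian type has a characteristic number, the Toledo invariant, which is bounded in terms of the Euler characteristic. Extending a theorem of Goldman, Burger, Iozzi and Wienhard \cite{BIW} proved that the representations attaining the bound are discrete and faithful. Their result covers every hyperbolic surface of finite area and puts no condition on the cusps. They also showed that the Zariski closure of such a representation is reductive with compact centralizer, and Savini \cite{Sav} obtained the same conclusion for the algebraic hull of a maximal measurable cocycle.

For a hyperbolic manifold $M=\Gamma\backslash\Hy^n$ of finite volume and higher dimension, the classical counterpart is volume rigidity. The volume of a representation $\Gamma\to\SO(n,1)$ is at most the volume of $M$, and equality characterizes the holonomy. For cusped manifolds this is due to Francaviglia and Klaff \cite{FK} and to Bucher, Burger and Iozzi \cite{BBI}.

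When $n$ is even, the two invariants belong to one family. A flat bundle with holonomy in $\SO(n,q)$ splits topologically as the sum of a positive subbundle $E^+$ of rank $n$ and a negative one. Up to normalization, the Euler number of $E^+$ is the Toledo invariant for $n=2$ and the volume for $q=1$. The groups $\SO(n,q)$ also play a central role in the search for higher dimensional analogues of higher Teichm\"uller spaces \cite{Wie}. Indeed Barbot \cite{Bar}, for $q=2$, and Beyrer and Kassel \cite{BK}, in general, proved that when $M$ is closed every deformation of the holonomy in $\SO(n,q)$ is discrete and faithful. This leads to the following

\begin{problem}
Is the Euler number of a representation $\Gamma\to\SO(n,q)$ bounded by $|\chi(M)|$? Are the representations attaining this bound discrete and faithful?
\end{problem}

The usual estimate by the Gromov norm does not answer the first question. For $n=4$ and $q\geq2$, Bucher's computation for products of surfaces \cite{Buc} shows that the Euler class has norm at least $1/6$. The simplicial volume of a closed hyperbolic $4$-manifold exceeds $48\chi(M)$, so the resulting bound is larger than $8\chi(M)$.

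We use signatures instead. The idea of controlling characteristic numbers of flat bundles through twisted signatures goes back to Lusztig \cite{Lus} and Gromov \cite{Gro}. For surfaces with boundary it was developed by Kim, Pansu and Wan \cite{KPW}. We define the Euler number $\eu(\rho)$ as the normalized $L^2$-signature of $M$ with coefficients in the spinor representation (Definition \ref{def:eu}). For closed $M$ this is the usual Euler number of $E^+$. A theorem of Boschheidgen and Jaikin-Zapirain \cite{BJ} on twisted $L^2$-Betti numbers then gives the expected bound and part of the expected structure.

\begin{introprop}\label{prop:bound}
Let $n$ be even and let $\Gamma\leq\SO(n,1)$ be a torsion-free lattice. The function $\eu$ is continuous on $\mathrm{Hom}(\Gamma,\SO(n,q))$ and it satisfies
$$|\eu(\rho)|\leq|\chi(M)|.$$
The holonomy attains equality. If $\rho$ attains equality, then the identity component of the Zariski closure of $\rho(\Gamma)$ is reductive and has compact centralizer.
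\end{introprop}

We call $\rho$ \emph{maximal} when equality holds. Our main result answers the second question in the negative.

\begin{introthm}\label{thm:main}
For each $n\in\{4,6,8\}$ there are a torsion-free non-uniform lattice $\Gamma\leq\SO(n,1)$, an integer $q$ and a continuous path of maximal representations
$$\rho_t:\Gamma\to\SO(n,q),\qquad t\in[0,1],$$
such that $\rho_0$ is the holonomy and no $\rho_t$ with $t>0$ is both discrete and faithful. For $n=4$ one can take $q=2$ and arrange that
\begin{enumerate}
\item for all but countably many $t$, the representation $\rho_t$ is injective and its image is dense in $\SO(4,2)$;
\item $\rho_1$ takes values in a product of two closed surface groups in $\SO(2,1)\times\SO(2,1)$.
\end{enumerate}
\end{introthm}

The examples come from varying the Gram matrix of a right-angled polytope. Such variations were used by Danciger, Gu\'eritaud and Kassel \cite{DGK} and by Lee and Marquis \cite{LM} to construct discrete subgroups of $\mathrm O(p,q)$. We make two parallel facets meet, as in the generalized Dehn fillings of Kerckhoff and Storm \cite{KS} and of Choi, Lee and Marquis \cite{CLM}. The new point is that, above dimension two, this can be done without lowering the Euler number.

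For a uniform lattice, a measurable cocycle has an Euler number, defined by pulling back a bounded Euler class as in \cite{Sav}. The representation $\rho_1$ gives the following

\begin{introprop}\label{prop:cocycle}
Let $N=\Delta\backslash\Hy^4$ be any closed oriented hyperbolic $4$-manifold. There are a standard Borel probability $\Delta$-space $\Omega$ and a measurable cocycle $\sigma:\Delta\times\Omega\to\SO(4,2)$ which has Euler number $\pm\chi(N)$ and takes values in a product of two closed surface groups in $\SO(2,1)\times\SO(2,1)$.
\end{introprop}

We do not decide whether maximal \emph{representations} of uniform lattices are always discrete and faithful, and we have no examples for $n\geq10$. For non-uniform lattices one could also define an Euler number through relative bounded cohomology. We do not compare the two definitions in general, but Lemma \ref{lem:relative} shows that both give $\pm\chi(M)$ for the non-faithful representation $\rho_1$ in dimension four.

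\subsection*{Plan of the paper}
Section \ref{sec:prelim} collects what we need about twisted $L^2$-cohomology, signatures and spinors. In Section \ref{sec:maximal} we study how the signature varies with the representation and we prove Proposition \ref{prop:bound}. Theorem \ref{thm:main} is proved in Section \ref{sec:polytopes}, and Proposition \ref{prop:cocycle} in Section \ref{sec:cocycles}.

\section{Preliminary definitions and results}\label{sec:prelim}

Throughout the paper $n=2k$ and $\Gamma\leq\SO(n,1)$ is a torsion-free lattice. From now on $M$ denotes a triangulated compact core of $\Gamma\backslash\Hy^n$. Its boundary is a possibly empty union of $\pi_1$-injective flat manifolds.

\subsection{Twisted $L^2$-cohomology}

We refer to \cite{Luc} for Hilbert $\Gamma$-modules, their von Neumann dimension $\dim_\Gamma$ and the associated rank $\rk_\Gamma$.

Let $\pi:\Gamma\to\mathrm{GL}(V)$ be a complex representation of finite dimension $m$. We denote by $(C^\bullet,d)$ the simplicial cochain complex of $(M,\partial M)$ with coefficients in $V\otimes\ell^2\Gamma$. Once lifts of the simplices are fixed, the Hilbert modules $C^j$ do not depend on $\pi$. The differential is obtained from a matrix over $\Z\Gamma$ by the substitution $\gamma\mapsto\pi(\gamma)\otimes\gamma$, so it depends continuously on $\pi$ in operator norm.

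\begin{thm}[Boschheidgen and Jaikin-Zapirain \cite{BJ}]\label{thm:twist}
Let $\Gamma$ be a sofic group, let $A$ be a matrix over $\C\Gamma$ and let $\pi:\Gamma\to\mathrm{GL}_m(\C)$ be a representation. If $A_\pi$ is obtained from $A$ by the substitution above, then $\rk_\Gamma A_\pi=m\rk_\Gamma A$.
\end{thm}

Our lattices are residually finite, hence sofic. The $L^2$-Betti numbers of $M$ vanish outside degree $k$, where the value is $|\chi(M)|$, and those of $\partial M$ all vanish \cite{CG,Luc}. Theorem \ref{thm:twist} therefore has the following consequences for every $\pi$.

\begin{itemize}
\item[(a)] The dimension of $\ker(d|_{C^k})$ depends only on $m$.
\item[(b)] The reduced cohomology of $\partial M$ with coefficients in $V\otimes\ell^2\Gamma$ vanishes.
\item[(c)] The reduced cohomology of $C^\bullet$ is concentrated in degree $k$, where it has dimension $m|\chi(M)|$.
\end{itemize}

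\subsection{The twisted $L^2$-signature}

For a self-adjoint equivariant operator $A$ on a finitely generated Hilbert $\Gamma$-module, let $\sig A$ be the dimension of its positive spectral subspace minus that of the negative one.

Suppose that $\pi$ preserves a non-degenerate Hermitian form $h$ on $V$, possibly indefinite. Together with the scalar product of $\ell^2\Gamma$, it defines a bounded sesquilinear form
$$(\alpha,\beta)\mapsto i^k\langle\alpha\cup_h\beta,[M,\partial M]\rangle$$
on $C^k$. On cocycles this form is Hermitian, and it descends to reduced cohomology. There it is non-degenerate, by Poincar\'e--Lefschetz duality and (b). We call it the \emph{intersection form}.

Let $F_\pi$ be the self-adjoint operator on $C^k$ which represents the Hermitian part of the form. It is norm continuous in $\pi$. Let $P_\pi$ be the orthogonal projection onto the cocycles.

\begin{defn}
The \emph{twisted $L^2$-signature} of $\pi$ is $\tau(\pi):=\sig(P_\pi F_\pi P_\pi)$.
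\end{defn}

This is the signature of the intersection form. It is invariant under conjugation in $\mathrm U(V,h)$ and additive on orthogonal sums. It changes sign with $h$, and it is multiplied by the index when we pass to a subgroup of finite index. Non-degeneracy and (c) give
\begin{equation}\label{eq:rank}
|\tau(\pi)|\leq\rk_\Gamma(P_\pi F_\pi P_\pi)=m|\chi(M)|,
\end{equation}
with equality exactly when the intersection form is definite.

The $L^2$ de Rham isomorphism identifies the intersection form with $i^k\int h(\alpha\wedge\beta)$. Here $\alpha,\beta$ are square integrable harmonic $V$-valued forms on the universal cover of $M$, with relative boundary conditions (see \cite{Luc,LS}). Since $M$ is compact, any positive metric on the flat bundle may be used.

Suppose now that $M$ is closed, and split the flat bundle as $V^+\oplus V^-$, with $h$ positive on $V^+$ and negative on $V^-$. By Atiyah's $L^2$-index theorem \cite{Ati}, $\tau(\pi)$ is the ordinary twisted signature. The rational Pontryagin classes of $M$ vanish, so the twisted signature theorem \cite{Lus} reads
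\begin{equation}\label{eq:index}
\tau(\pi)=\pm2^k\langle\mathrm{ch}_k(V^+)-\mathrm{ch}_k(V^-),[M]\rangle,
\end{equation}
where the sign depends only on conventions.

\subsection{Spinors and the Euler number}

By adding a negative direction we may assume that $q$ is even. Let $V$ be the irreducible complex module of the Clifford algebra of $\R^{n,q}$, of dimension $m=2^{k+q/2}$. Fix an orthonormal basis with positive vectors $a_1,\dots,a_n$ and negative vectors $b_1,\dots,b_q$. Choose a scalar product on $V$ for which the $a_i$ are self-adjoint with square $1$ and the $b_j$ are skew-adjoint with square $-1$.

The element $\omega=i^ka_1\cdots a_n$ is a self-adjoint involution. For $i\neq j$, the products $a_ia_j$ and $b_ib_j$ are skew-adjoint and commute with $\omega$. The products $a_ib_j$ are self-adjoint and anticommute with $\omega$. Hence
$$h(v,w):=\langle\omega v,w\rangle$$
is invariant under $\Spin(n,q)$.

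Every representation $\rho:\Gamma\to\SO(n,q)$ lifts to $\Spin(n,q)$ on a subgroup $\Gamma'$ of finite index. Indeed the preimage of $\rho(\Gamma)$ is finitely generated and linear, so it has a finite index subgroup which avoids $-1$. Let $\pi$ be the resulting representation of $\Gamma'$ on $V$. Two lifts agree on a subgroup of finite index, so $\tau(\pi)/[\Gamma:\Gamma']$ depends only on $\rho$.

If $E^+\oplus E^-$ is the splitting of the flat bundle of $\rho$, then $V^\pm=S^\pm(E^+)\otimes S(E^-)$, where $S$ and $S^\pm$ denote spinor and half-spinor bundles. The lowest term of $\mathrm{ch}(S^+(E^+))-\mathrm{ch}(S^-(E^+))$ is $\pm e(E^+)$. When $M$ is closed, Equation \eqref{eq:index} thus gives
$$\tau(\pi)=\pm m\,[\Gamma:\Gamma']\,\langle e(E^+),[M]\rangle.$$

\begin{defn}\label{def:eu}
The \emph{Euler number} of $\rho$ is
$$\eu(\rho):=\pm\frac{\tau(\pi)}{m\,[\Gamma:\Gamma']},$$
with the sign for which $\eu(\rho)=\langle e(E^+),[M]\rangle$ on closed manifolds.
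\end{defn}

Adding two negative directions replaces $V$ by $V\oplus V$, so it does not change $\eu(\rho)$.

\section{Maximal representations}\label{sec:maximal}

\subsection{Variation of the signature}

We first show that the signature is always continuous. We then give a condition on the cusps under which it is constant.

\begin{lem}\label{lem:continuous}
The function $\tau$ is continuous on $\mathrm{Hom}(\Gamma,\mathrm U(V,h))$.
\end{lem}

\begin{proof}
Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm defined by the von Neumann trace. Consider uniformly bounded self-adjoint operators $A_j$ such that $\|A_j-A\|_2\to0$ and $\dim_\Gamma\ker A_j=\dim_\Gamma\ker A$. For every continuous function $f$ we have $\|f(A_j)-f(A)\|_2\to0$. Hence the spectral measures $\mu_j$ converge weakly to that of $A$. They all have the same atom at $0$, so
$$\lim_{\delta\to0}\limsup_{j\to\infty}\mu_j(\{0<|s|\leq\delta\})=0.$$
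It follows that the spectral projections of $A_j$ for $\{0\}$, $(0,\infty)$ and $(-\infty,0)$ converge in $\|\cdot\|_2$ to those of $A$.

Now let $\pi_j\to\pi$. By (a), this observation applies to $d^*d$ on $C^k$, and it shows that $\|P_{\pi_j}-P_\pi\|_2\to0$. By Equation \eqref{eq:rank}, it then applies to $P_{\pi_j}F_{\pi_j}P_{\pi_j}$, and it shows that $\tau(\pi_j)\to\tau(\pi)$.
\end{proof}

\begin{defn}
Suppose that the cusp subgroups of $\Gamma$ are abelian. We say that $\pi$ is \emph{hyperbolic at the cusps} if every cusp subgroup contains an element $\gamma$ such that $\pi(\gamma)$ has no eigenvalue of modulus one.
\end{defn}

\begin{lem}\label{lem:constant}
The function $\tau$ is constant along any continuous path of representations which are hyperbolic at the cusps.
\end{lem}

\begin{proof}
Let $T$ be a boundary component and let $\gamma\in\pi_1(T)$ be as in the definition. The operator $\pi(\gamma)\otimes\gamma-1$ is invertible on $V\otimes\ell^2\Gamma$. Since $\gamma$ is central in $\pi_1(T)$, this operator induces a chain map of the twisted complex of $T$ which is homotopic to zero. That complex is therefore contractible.

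As a consequence, the cap product with $[M,\partial M]$, followed by the projection to relative chains, is a chain homotopy equivalence from $C^\bullet$ to its dual complex. After symmetrization, it makes $C^\bullet$ a Hilbert--Poincar\'e complex in the sense of Higson and Roe \cite[Section 3]{HR}. Let $S$ be the self-adjoint duality operator and put $D=d+d^*$. It is shown there that $D+S$ is invertible for every such complex. Both $D$ and $S$ are norm continuous in $\pi$, so $\sig(D+S)$ is constant along the path.

It remains to identify this number with $\pm\tau(\pi)$. For $s>0$ the operator $sS$ is also a duality operator, so $\sig(D+sS)$ does not depend on $s$. Decompose the total space of $C^\bullet$ as $K_0\oplus K_1\oplus K_2$, using the spectral subspaces of $|D|$ for $\{0\}$, $(0,\delta)$ and $[\delta,\infty)$. Discarding $K_1$ changes the signature by at most $\dim_\Gamma K_1$, which tends to $0$ with $\delta$.

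On $K_2$ the operator $D$ is invertible. It has signature zero there, because it anticommutes with the parity of the degree. For small $s$, the compression of $D+sS$ to $K_2$ has the same two properties. Its Schur complement on $K_0$ is $s(S_0+O(s))$, where $S_0$ is the compression of $S$ to $K_0$.

By (c), $K_0$ is the space of harmonic cochains of degree $k$, and $S_0$ represents the intersection form up to a fixed sign. In particular $S_0$ is injective, so $\sig(S_0+O(s))\to\sig S_0=\pm\tau(\pi)$. We conclude by letting first $s$ and then $\delta$ tend to $0$.
\end{proof}

\subsection{The sharp bound}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
The inequality is Equation \eqref{eq:rank}. A lift of $\rho|_{\Gamma'}$ extends continuously to all nearby representations, since $\Gamma'$ is finitely presented. Continuity thus follows from Lemma \ref{lem:continuous}.

Consider the holonomy. The group $\Spin(n,1)$ acts on the flat bundle $\Hy^n\times V$ and preserves a positive metric on it. Let $Z$ be the space of closed square integrable $V$-valued $k$-forms on $\Hy^n$. Neither $Z$ nor the form $i^k\int h(\alpha\wedge\beta)$ on it depends on a lattice.

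For a uniform lattice, $E^+$ is the tangent bundle, so $\eu=\chi(M)$. Equality holds in \eqref{eq:rank}, and the intersection form is definite. Since uniform lattices exist, the form on $Z$ is semidefinite.

For a non-uniform lattice, represent the classes of $(M,\partial M)$ by harmonic forms with relative boundary conditions. Their pullbacks to the boundary vanish, so their extensions by zero to $\Hy^n$ belong to $Z$. The intersection form is then semidefinite. Being non-degenerate, it is definite, and the holonomy is maximal.

Finally, let $\rho$ be maximal. Pass to a subgroup of finite index on which $\rho$ lifts and has connected Zariski closure. We claim that $\pi$ preserves no isotropic subspace $U\neq0$. Otherwise write $V=U\oplus V_0\oplus U'$, where $U'$ is isotropic and dual to $U$, and $V_0=(U\oplus U')^\perp$. Conjugate $\pi$ by $\mathrm{diag}(s,1,s^{-1})$ and let $s\to0$. The limit is block diagonal, and it has the same signature by Lemma \ref{lem:continuous}. The block $U\oplus U'$ has signature zero, because $\mathrm{diag}(1,-1)$ commutes with it and reverses $h$. Thus $|\tau(\pi)|\leq(m-2\dim U)|\chi(M)|$, which contradicts maximality.

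By the claim, every invariant subspace of $V$ is non-degenerate. Hence $\pi$ is completely reducible and the Zariski closure is reductive. Its centralizer is then reductive as well. If it were not compact, it would contain a non-trivial one-parameter subgroup which acts diagonalizably on $V$ with positive eigenvalues. An eigenspace for an eigenvalue different from $1$ would be isotropic and invariant, against the claim.
\end{proof}

\section{Deformations of right-angled polytopes}\label{sec:polytopes}

\subsection{Paths of Gram matrices}

Let $P\subset\Hy^n$ be a non-compact right-angled polytope of finite volume, with set of facets $\mathcal F$ and reflection group $W$. Such polytopes exist for $n=4,6,8$ by Potyagailo and Vinberg \cite{PV}.

The Gram matrix of $P$ has the form $B_0=I-A$ and has signature $(n,1)$ modulo its kernel. The entry $A_{rs}$ is $0$ if the facets $r,s$ are equal or adjacent, and $1$ if they are parallel. The link of an ideal vertex is a cube. Its $n-1$ pairs of opposite faces give pairs $\{r_i,s_i\}$ of parallel facets, and the products $r_is_i$ generate a subgroup of $W$ isomorphic to $\Z^{n-1}$.

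\begin{defn}
A continuous path $B_t$ of symmetric matrices starting at $B_0$ is \emph{admissible of type $q$} if
\begin{enumerate}
\item its diagonal entries are $1$ and its entries for adjacent facets are $0$;
\item there are continuous families of mutually orthogonal $B_t$-invariant subspaces $R_t^+,R_t^-\subset\R^{\mathcal F}$, of dimensions $n$ and $q$, such that $B_t$ is positive on $R_t^+$, non-positive on $R_t^-$ and zero on $(R_t^+\oplus R_t^-)^\perp$.
\end{enumerate}
\end{defn}

Given such a path, choose continuous orthonormal frames to identify $R_t^+\oplus R_t^-$ with $\R^{n,q}$. The columns $e_s(t)$ of $|B_t|^{1/2}$ become vectors of $\R^{n,q}$ with Gram matrix $B_t$. Sending $s$ to the reflection in $e_s(t)$ defines a continuous path of representations
$$\rho_t:W\to\mathrm O(n,q).$$
The vectors $e_s(0)$ span a copy of $\R^{n,1}$, so we may choose the frames in such a way that $\rho_0$ is the holonomy.

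Let $\Gamma$ be a finite index subgroup of $[W,W]$ on which $\rho_0$ lifts to $\Spin(n,q)$. It is torsion-free, and each of its cusp subgroups has finite index in a conjugate of one of the groups $\Z^{n-1}$ above. By continuity $\rho_t(\Gamma)\subset\SO(n,q)$, and the lift extends along the path.

\begin{prop}\label{prop:path}
Let $B_t$ be admissible. Suppose that, for every $t>0$, each ideal vertex has a pair of opposite facets whose entry in $B_t$ is smaller than $-1$. Then $\rho_t|_\Gamma$ is maximal for every $t$. If moreover some pair of parallel facets has its entry of $B_t$ in $(-1,1)$, then $\rho_t|_\Gamma$ is not both discrete and faithful.
\end{prop}

\begin{proof}
If $(B_t)_{rs}<-1$, the plane spanned by $e_r$ and $e_s$ has signature $(1,1)$. The element $\rho_t(rs)$ is a non-trivial boost on this plane and the identity on its orthogonal complement. A lift of a boost with parameter $\ell$ acts on spinors with eigenvalues of modulus $e^{\pm\ell/2}$. Every cusp subgroup of $\Gamma$ contains a conjugate of a non-zero power of such an element. Hence the spinor representations are hyperbolic at the cusps for $t>0$.

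By Lemma \ref{lem:constant}, $\eu(\rho_t)$ is constant for $t>0$. By Proposition \ref{prop:bound} this constant equals $\eu(\rho_0)$, which is maximal.

If $r,s$ are parallel and $|(B_t)_{rs}|<1$, then $\rho_t(rs)$ is a rotation of a positive plane. The element $rs$ has infinite order in $W$, so $\rho_t$ maps an infinite cyclic subgroup of $\Gamma$ into a compact group.
\end{proof}

\begin{rem}
For $n=2$ an ideal vertex has only one pair of opposite facets. The two hypotheses of Proposition \ref{prop:path} are then incompatible, in agreement with \cite{BIW}.
\end{rem}

\subsection{An explicit path in dimension four}\label{sec:petersen}

The four-dimensional polytope of \cite{PV} has ten facets and five ideal vertices. Any two facets are adjacent or parallel, and the parallel pairs are the edges of the Petersen graph. Label the vertices of this graph by $u_i,v_i$, with $i\in\Z/5$, so that its edges are
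$$u_iu_{i+1},\qquad v_iv_{i+2},\qquad u_iv_i.$$
We call \emph{spokes} the edges of the last kind. The three opposite pairs at the $i$-th ideal vertex are $\{u_i,v_i\}$, $\{u_{i+2},u_{i+3}\}$ and $\{v_{i+1},v_{i+4}\}$.

Let $\varphi$ be the golden ratio. For $t\in[0,1]$ put
$$x=1+t(\varphi-1),\qquad y=\sqrt{1+x-x^2}.$$
As $t$ goes from $0$ to $1$, the number $y$ decreases from $1$ to $0$. Let $B_t$ have diagonal entries $1$, entries $-y$ on the spokes, entries $-x$ on the other edges, and zeros elsewhere.

\begin{lem}\label{lem:admissible}
The path $B_t$ is admissible of type $2$.
\end{lem}

\begin{proof}
The Fourier transform on $\Z/5$ splits $B_t$ into the blocks
$$\begin{pmatrix}1-2x\cos(2\pi j/5)&-y\\-y&1-2x\cos(4\pi j/5)\end{pmatrix},\qquad j\in\Z/5.$$
For $j\neq0$, the numbers $2\cos(2\pi j/5)$ and $2\cos(4\pi j/5)$ have sum $-1$ and product $-1$. The block has trace $2+x$ and determinant $1+x-x^2-y^2=0$. We take for $R_t^+$ the four-dimensional eigenspace of $B_t$ with eigenvalue $2+x$.

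The block $j=0$ has eigenvalues $1-2x\pm y$. They are non-positive, and both are negative for $t>0$. We take the corresponding plane for $R_t^-$.
\end{proof}

\begin{lem}\label{lem:dense}
If $0<t<1$ and $\arccos y\notin\pi\mathbb Q$, then $\rho_t(\Gamma)$ is dense in $\SO(4,2)$.
\end{lem}

\begin{proof}
Let $\mathfrak h\subset\mathfrak{so}(4,2)=\Lambda^2\R^{4,2}$ be the Lie algebra of the closure of $\rho_t(W)$. It is invariant under $\rho_t(W)$. Since $\rho_t(u_0v_0)$ is an irrational rotation, $\mathfrak h$ contains $e_{u_0}\wedge e_{v_0}$.

In this proof, neighbours are taken in the Petersen graph. Suppose that $e_a\wedge e_b\in\mathfrak h$, and that $s\neq b$ is a neighbour of $a$ but not of $b$. Then
$$\rho_t(s)(e_a\wedge e_b)-e_a\wedge e_b=-2(B_t)_{as}\,e_s\wedge e_b,$$
so $e_s\wedge e_b\in\mathfrak h$. In particular $e_{u_1}\wedge e_{v_0}\in\mathfrak h$.

The six non-neighbours of any vertex form a hexagon, and the complement of the Petersen graph is connected. Repeating the previous step, we get $e_s\wedge e_b\in\mathfrak h$ for all pairs of non-neighbours. If $r,s$ are neighbours, choose a vertex $b$ which is a neighbour of neither. Then $[e_r\wedge e_b,e_s\wedge e_b]=\pm e_r\wedge e_s$ lies in $\mathfrak h$.

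The vectors $e_s$ span $\R^{4,2}$, so $\mathfrak h=\mathfrak{so}(4,2)$. The claim follows because $\Gamma$ has finite index in $W$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ be a polytope as above, of dimension $n\in\{4,6,8\}$. Fix a pair $\{r,s\}$ of parallel facets. Let $E$ be the symmetric matrix with entries $1$ in positions $(r,s)$ and $(s,r)$, and zeros elsewhere.

On the unit sphere of $\R^{\mathcal F}$, the quadratic form of $E$ has maximum $1$. This maximum is attained only on the line spanned by the sum of the basis vectors $\delta_r$ and $\delta_s$. That line does not lie in $\ker B_0$, since $e_r(0)+e_s(0)\neq0$. We may therefore choose $\eta>0$ such that $-I+(1+\eta)E$ is negative definite on $\ker B_0$. Put
$$B_t=B_0+t\bigl(-A+(1+\eta)E\bigr).$$

The matrix $A$ is the identity on $\ker B_0$, so the derivative of $B_t$ is negative definite there. For small $t>0$, all the zero eigenvalues of $B_0$ become negative, and $B_t$ has exactly $n$ positive eigenvalues. On a short interval the path is thus admissible of type $|\mathcal F|-n$.

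The entry of $\{r,s\}$ is $-1+t\eta$. Every other parallel pair has entry $-1-t$, and every ideal vertex has such a pair because $n-1\geq2$. After rescaling $t$, Proposition \ref{prop:path} gives the first statement.

For $n=4$ we use instead the path of Section \ref{sec:petersen}. For $t>0$ we have $x>1$ and $0\leq y<1$. By Lemma \ref{lem:admissible}, both parts of Proposition \ref{prop:path} apply with $q=2$.

Let $\gamma\in\Gamma$ be non-trivial. For $t>0$, the condition $\rho_t(\gamma)=1$ means that $\langle\rho_t(\gamma)e_r,e_s\rangle=\langle e_r,e_s\rangle$ for all facets $r,s$. These equations are polynomial in $(x,y)$, hence analytic in $t\in(0,1)$. They fail for small $t$, because $\rho_0(\gamma)\neq1$. So they have at most countably many solutions. Together with Lemma \ref{lem:dense}, this proves (1).

At $t=1$ we have $y=0$. The vectors $e_{u_i}$ and the vectors $e_{v_i}$ span two orthogonal copies of $\R^{2,1}$. Each family has the Gram matrix of the regular right-angled hyperbolic pentagon. Thus $\rho_1(W)$ is the product of two pentagon reflection groups. Choose in these groups orientable closed surface subgroups $\Lambda_u,\Lambda_v$ of finite index. Replacing $\Gamma$ by $\Gamma\cap\rho_1^{-1}(\Lambda_u\times\Lambda_v)$ gives (2).
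\end{proof}

\section{Measurable cocycles of uniform lattices}\label{sec:cocycles}

Let $L=\SO(4,1)$ and $G=\SO(4,2)$. Since $G$ is of Hermitian type, a theorem of Hartnick and Ott \cite{HO} shows that the Euler class of $E^+$ comes from a class $e_b\in\mathrm H^4_{cb}(G;\R)$. We fix any such class.

Let $\Delta\leq L$ be a torsion-free uniform lattice, put $N=\Delta\backslash\Hy^4$, and let $\sigma:\Delta\times\Omega\to G$ be a measurable cocycle over a probability $\Delta$-space $(\Omega,\mu)$. The pullback $\mathrm H^4_b(\sigma):\mathrm H^4_{cb}(G;\R)\to\mathrm H^4_b(\Delta;\R)$ of \cite[Section 2.3]{Sav} sends the class of a cochain $\psi$ to the class of
$$(\gamma_0,\dots,\gamma_4)\mapsto\int_\Omega\psi\bigl(\sigma(\gamma_0^{-1},\xi)^{-1},\dots,\sigma(\gamma_4^{-1},\xi)^{-1}\bigr)\,d\mu(\xi).$$

\begin{defn}
The \emph{Euler number} of $\sigma$ is $\langle\mathrm H^4_b(\sigma)(e_b),[N]\rangle$.
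\end{defn}

When $\sigma$ is a representation, this is the usual Euler number.

Let now $\Gamma$, $M$ and $\rho_1:\Gamma\to\Lambda_u\times\Lambda_v$ be as at the end of Section \ref{sec:polytopes}. The components of $\partial M$ have amenable fundamental group, so $\mathrm H^4_b(M,\partial M;\R)\cong\mathrm H^4_b(\Gamma;\R)$. Bounded classes of $\Gamma$ can therefore be evaluated on $[M,\partial M]$.

\begin{lem}\label{lem:relative}
We have $\langle\rho_1^*e_b,[M,\partial M]\rangle=\pm\chi(M)$.
\end{lem}

\begin{proof}
Let $Q$ be the product of the two pentagons, with its facets labelled by the $u_i$ and the $v_i$. The facets $u_i,u_j$ are adjacent only if $j-i=\pm2$, and $v_i,v_j$ only if $j-i=\pm1$. Hence the five squares $u_i\cap v_i$ are pairwise disjoint.

Truncating these squares separates $u_i$ from $v_i$ and creates five cubical facets. The result has the same face lattice as $P$ with its ideal vertices truncated. The two truncated polytopes are thus related by a face-preserving homeomorphism.

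Let $X=(\Lambda_u\times\Lambda_v)\backslash(\Hy^2\times\Hy^2)$. The preimage of the five squares in $X$ is a disjoint union of closed flat surfaces. Let $\nu$ be an open tubular neighbourhood of it. The homeomorphism above gives a finite covering $M\to X\setminus\nu$ which induces $\rho_1$. If $d$ is its degree, then $\chi(M)=d\,\chi(X)$.

The components of $\nu$ have amenable fundamental group, so $\mathrm H^4_b(X,\overline\nu;\R)\cong\mathrm H^4_b(X;\R)$. By naturality,
$$\langle\rho_1^*e_b,[M,\partial M]\rangle=\pm d\,\langle e(E^+),[X]\rangle=\pm d\,\chi(X),$$
since over $X$ the bundle $E^+$ is the tangent bundle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cocycle}]
Let $\Omega=L/\Gamma$, with its invariant probability measure. Let $c:L\times\Omega\to\Gamma$ be the cocycle of a Borel section of $L\to\Omega$. We define $\sigma$ as the restriction of $\rho_1\circ c$ to $\Delta\times\Omega$.

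The pullback along $c$ is cohomological induction followed by integration over $\Omega$. In other words it is the transfer map $\mathrm T:\mathrm H^4_b(\Gamma;\R)\to\mathrm H^4_{cb}(L;\R)$ (see \cite{Mon}). Hence $\mathrm H^4_b(\sigma)(e_b)$ is the restriction of $\mathrm T(\rho_1^*e_b)$ to $\Delta$.

By \cite{BBI}, for every $\alpha\in\mathrm H^4_b(\Gamma;\R)$ the image of $\mathrm T(\alpha)$ in $\mathrm H^4_c(L;\R)$ is the volume class multiplied by $\langle\alpha,[M,\partial M]\rangle/\mathrm{vol}(\Gamma\backslash\Hy^4)$. By Lemma \ref{lem:relative} and the Gauss--Bonnet formula, the Euler number of $\sigma$ is
$$\pm\chi(M)\,\frac{\mathrm{vol}(N)}{\mathrm{vol}(\Gamma\backslash\Hy^4)}=\pm\chi(N).$$
By construction $\sigma$ takes values in $\Lambda_u\times\Lambda_v$.
\end{proof}

\end{document}
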